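\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[The fully nonlinear one-phase problem]{The critical dimension for the\\ fully nonlinear one-phase problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study least supersolutions of the one-phase free boundary problem governed by a uniformly elliptic equation $F(D^2u)=0$. In the plane we prove that the free boundary is locally one $C^{1,\alpha}$ curve, or two such curves tangent to each other. No convexity, smoothness or homogeneity of $F$ is needed. In $\R^3$ we construct least supersolutions whose free boundary is a double cone, both for concave and for convex rotation invariant operators. Conical singularities therefore first appear in dimension three, whereas for minimizers of the Alt--Caffarelli functional they first appear in dimension seven.
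\end{abstract}

\maketitle

\section{Introduction}
This paper concerns nonnegative viscosity solutions of
\begin{equation}\label{e:main}
\begin{aligned}
F(D^2u)&=0 &&\text{in } \{u>0\},\\
|\nabla u|&=1 &&\text{on } \partial\{u>0\},
\end{aligned}
\end{equation}
in a domain $D\subset\R^n$, where $F$ is uniformly elliptic and $F(0)=0$. We ask in which dimensions the free boundary $\partial\{u>0\}$ must be regular at every point.

Solutions of \eqref{e:main} are not determined by their boundary values, and in general there is no energy to minimize. One selects a solution by Perron's method, as the least supersolution with given boundary values. We only use the local form of this property. A supersolution $u$ is \emph{minimal} in $D$ if the only supersolution $w\le u$ that agrees with $u$ outside a compact subset of $D$ is $u$ itself. Minimal supersolutions solve \eqref{e:main}, and we call them minimal solutions. We first review what is known for the Laplacian and for nonlinear operators.

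\subsection{The variational problem}
When $F$ is the trace, \eqref{e:main} is the Euler--Lagrange problem for $\int|\nabla u|^2+\chi_{\{u>0\}}$. Minimizers have smooth free boundaries for $n=2$ by Alt and Caffarelli \cite{AC}, for $n=3$ by Caffarelli, Jerison and Kenig \cite{CJK}, and for $n=4$ by Jerison and Savin \cite{JS}. The recent preprint \cite{O} extends this to $n\le6$. De Silva and Jerison \cite{DJ} proved that an axially symmetric cone in $\R^7$ is a singular minimizer. All of these regularity results use the energy. For $n\ge3$ they rest on the monotonicity formula of Weiss \cite{We}, which makes blow-ups homogeneous, and on the second variation.

\subsection{Fully nonlinear operators}
Caffarelli \cite{C} developed a theory of viscosity solutions, and constructed solutions by Perron's method. Wang \cite{W1} and Feldman \cite{Fe} extended the regularity theory to fully nonlinear operators. De Silva, Ferrari and Salsa \cite{DFS} proved that flat free boundaries are $C^{1,\alpha}$ for every uniformly elliptic $F$. For concave $F$, solutions with locally finite perimeter were constructed by Perron's method in \cite{W2,STV} and by singular perturbation in \cite{RT}. Their free boundaries are regular $\mathcal H^{n-1}$-almost everywhere. (In \cite{C,W2,STV} the infimum is taken over strict supersolutions lying above a fixed subsolution. Here it is taken over all supersolutions.)

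De Silva and Savin \cite{DS} classified the global Lipschitz solutions of the two-phase problem that change sign. This leaves the one-phase problem as the source of possible singularities. There, neither a monotonicity formula nor a second variation is available. To our knowledge, regularity at every point was open even in the plane, and no conical singularity of a minimal solution was known below dimension seven.

\subsection{Main Results}
Our first theorem treats the plane.

\begin{theorem}\label{t:plane}
Let $F$ be uniformly elliptic with $F(0)=0$, and let $u$ be a minimal solution in $D\subset\R^2$. In a neighborhood of any free boundary point, $\{u>0\}$ is either the region on one side of a $C^{1,\alpha}$ curve, or the disjoint union of two such regions whose boundaries are tangent at that point.
\end{theorem}

The second alternative cannot be dropped, since $|x_2|$ is minimal for every $F$; see Remark \ref{r:double}. The proof also gives a Liouville theorem with no growth assumption.

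\begin{corollary}\label{c:liouville}
Up to a rigid motion, a nonzero minimal solution in $\R^2$ is $x_2^+$ or $x_2^++(-x_2-b)^+$ for some $b\ge0$.
\end{corollary}

Theorem \ref{t:plane} fails in $\R^3$ for the extremal operators introduced by Pucci \cite{P}. Writing $\mu_{\min}$ and $\mu_{\max}$ for the extreme eigenvalues, these are
\begin{equation}\label{e:pucci}
F_a(M)=\begin{cases}
a\tr M+(1-a)\mu_{\min}(M), &0<a\le1,\\
\tr M+(a-1)\mu_{\max}(M), &a\ge1.
\end{cases}
\end{equation}
They are uniformly elliptic, rotation invariant and homogeneous of degree one. The operator $F_a$ is concave for $a\le1$ and convex for $a\ge1$. In Section \ref{s:cone} we describe a $1$-homogeneous solution $u_a$ in $\R^3$ whose free boundary is a circular double cone.

\begin{theorem}\label{t:space}
There is $a_0>0$ such that the following statements hold for $F=F_a$ in $\R^3$.
\begin{enumerate}
\item If $0<a\le a_0$ or $a\ge100$, then in every ball $u_a$ is the least supersolution with its boundary values. In particular, $u_a$ is minimal.
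\item If $a\ge100$, then $u_a$ is the only solution in $\R^3$ that agrees with $u_a$ outside a compact set.
\end{enumerate}
The same is true in $\R^n$, $n>3$, when $u_a$ is extended to be constant in the additional variables. The singular set is then an $(n-3)$-plane.
\end{theorem}

Thus the critical dimension is three, and this remains so within the concave operators and within the convex ones. We do not decide whether the singular set always has dimension at most $n-3$.

To prove Theorem \ref{t:plane}, we cut $\{u>0\}$ along a segment joining two free boundary points and solve the equation in the slit domain. The gradient of the new function cannot have a maximum greater than one on a straight slit, so we obtain a smaller supersolution. Gradient bounds on flat pieces of a boundary were used in a related way by Henrot and Shahgholian \cite{HS} for convex Bernoulli problems.

For Theorem \ref{t:space} we slide dilates of strict barriers, following \cite{DJ}. One of our barriers is obtained by subtracting a decaying homogeneous term, and its free boundary inequality is reduced to an estimate on the profile of the cone. This device appears in \cite{DJ} and in Allen \cite[Section 6]{Al}. All our barriers are checked by hand.

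\subsection{Outline and Notation}
Section \ref{s:prelim} contains the definitions and basic estimates. Theorem \ref{t:plane} and Corollary \ref{c:liouville} are proved in Section \ref{s:plane}. Section \ref{s:cone} introduces $u_a$ and reduces Theorem \ref{t:space} to the existence of barriers. These are built in Section \ref{s:convex} for large $a$ and in Section \ref{s:concave} for small $a$. The appendix shows that the least supersolution exists.

The notation is as follows.
\begin{itemize}
\item $\Omega(u)=\{u>0\}$ and $Z(u)=\{u=0\}$.
\item For fixed $0<\lambda\le\Lambda$, $\M^-(N)$ and $\M^+(N)$ are the infimum and supremum of $\tr(AN)$ over $\lambda I\le A\le\Lambda I$. Uniform ellipticity means $\M^-(N)\le F(M+N)-F(M)\le\M^+(N)$.
\item $\sigma>0$ is fixed so large that $\M^-(D^2|x|^{-\sigma})>0$ for $x\ne0$.
\item $c$ and $C$ are positive constants. In Sections \ref{s:prelim} and \ref{s:plane} they depend only on $n,\lambda,\Lambda$. Afterwards they are absolute.
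\end{itemize}

\section{Preliminaries}\label{s:prelim}
Let $u\ge0$ be continuous in $D$ and let $m>0$. We call $u$ an \emph{$m$-supersolution} if $F(D^2u)\le0$ in $\Omega(u)$ in the viscosity sense, and if
\[
\varphi\in C^2,\quad \varphi\le u\ \text{near }x_0,\quad \varphi(x_0)=u(x_0)=0\quad\Longrightarrow\quad|\nabla\varphi(x_0)|\le m.
\]
The last condition is automatic when $u$ is $m$-Lipschitz. A \emph{supersolution} is a $1$-supersolution. We write $u\in\mathcal P(m)$ if $u$ is an $m$-supersolution and $F(D^2u)=0$ in $\Omega(u)$.

We call $u$ a \emph{subsolution} if $F(D^2u)\ge0$ in $\Omega(u)$, and if there is no point $x_0\in D\cap\partial\Omega(u)$ and no $\varphi\in C^2$ with $\varphi^+\ge u$ near $x_0$, $\varphi(x_0)=0$ and $0<|\nabla\varphi(x_0)|<1$. A \emph{solution} is both a subsolution and a supersolution.

We use the following facts about $F(D^2u)=0$; see \cite{CC,CIL}. The comparison principle and interior $C^{1,\alpha}$ estimates hold. The Dirichlet problem is solved by Perron's method, and the data are attained at every boundary point that has a barrier. If $\ell$ is affine, then $v=u-\ell$ and $v=\partial_eu$ satisfy $\M^-(D^2v)\le0\le\M^+(D^2v)$. Hence the Harnack inequality, the strong maximum principle and the Hopf lemma apply to them. Finally, if $F(D^2v)=0$ in the half ball $B_1^+$ and $v$ vanishes continuously on the flat boundary, then by \cite{SS}
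\begin{equation}\label{e:bdry}
\|v\|_{C^{1,\alpha}(\overline{B_{1/2}^+})}\le C\|v\|_{L^\infty(B_1^+)}.
\end{equation}

Rigid motions and the dilations $u(rx)/r$ change $F$ but preserve $\lambda$ and $\Lambda$. In compactness arguments the operator may vary along the sequence, and we pass to a subsequence along which it converges locally uniformly.

We need the one-phase case of the flatness theorem of \cite{DFS}.

\begin{theorem}[De Silva, Ferrari and Salsa]\label{t:flat}
Given $L$, there are $\delta,\alpha>0$, depending on $n,\lambda,\Lambda,L$, with the following property. If $u$ is an $L$-Lipschitz solution in $B_1$ which is positive in $\{x_n>\delta\}$ and vanishes in $\{x_n\le-\delta\}$, then its free boundary is a $C^{1,\alpha}$ graph in $B_{1/2}$.
\end{theorem}

The remaining results of this section adapt standard arguments from \cite{AC,ACF,C}.

\begin{lemma}\label{l:closed}
If $u_k\in\mathcal P(m_k)$, $m_k\to m>0$ and $u_k\to u$ locally uniformly, then $u\in\mathcal P(m)$.
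\end{lemma}

\begin{proof}
The equation passes to the limit in $\Omega(u)$. Suppose that $\varphi$ touches $u$ from below at a zero $x_0$ and $|\nabla\varphi(x_0)|>m$. Put $\tilde\varphi=(1-\eta)\varphi-|x-x_0|^2$ and $\psi=\tilde\varphi+K\tilde\varphi^2$, with $\eta$ small and $K$ large. In a small closed ball about $x_0$ we have $\M^-(D^2\psi)>0$, $|\nabla\psi|>m$, and $\psi<u$ except at $x_0$. Therefore $u_k-\psi$ has a local minimum at some $x_k\to x_0$. For large $k$ this contradicts the equation if $u_k(x_k)>0$, and the free boundary condition if $u_k(x_k)=0$.
\end{proof}

\begin{lemma}\label{l:lip}
Let $u\in\mathcal P(m)$ in $D$.
\begin{enumerate}
\item If $d=\dist(x,Z(u))>0$ and $B_d(x)\Subset D$, then $u(x)\le Cmd$ and $|\nabla u(x)|\le Cm$.
\item If $D=\R^n$, $u$ is $L$-Lipschitz, and $|\nabla u|=L>0$ at a point of a component $G$ of $\Omega(u)$, then $G$ is a half-space and $u$ is affine in $G$.
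\item If $D=\R^n$ and $Z(u)\neq\emptyset$, then $u$ is $m$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the Harnack inequality and comparison, $c\,u(x)\big((d/|y-x|)^\sigma-1\big)$ lies below $u(y)$ for $|y-x|\ge d/2$. It touches $u$ at a zero nearest to $x$, so $u(x)\le Cmd$. The interior estimate now bounds $\nabla u(x)$.

(2) Let the gradient at the given point be $Le$. The strong maximum principle gives $\partial_eu\equiv L$ in $G$. So $\nabla u\equiv Le$, and $u$ equals an affine function $\ell$ in $G$. Since $\ell=0$ on $\partial G$, we have $G=\{\ell>0\}$.

(3) By (1), $L=\sup_{\Omega(u)}|\nabla u|$ is finite. Suppose $L>m$. Choose $x_k$ with $|\nabla u(x_k)|\to L$, and let $d_k=\dist(x_k,Z(u))$. A subsequence of $u(x_k+d_kx)/d_k$ converges locally uniformly, and in $C^1(B_{1/2})$, to an $L$-Lipschitz function $w\in\mathcal P(m)$ with $|\nabla w(0)|=L$. As $w\ge0$, we have $w(0)>0$. By (2), an affine function of slope $L$ touches $w$ from below at a zero. This is a contradiction.
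\end{proof}

Suppose $u$ is minimal in $D$, $B\Subset D$ is a ball, and $w\in C(\overline B)$ is a supersolution in $B$. Then
\begin{equation}\label{e:compare}
w\ge u\ \text{on }\partial B\quad\Longrightarrow\quad w\ge u\ \text{in }B.
\end{equation}
Indeed, replacing $u$ by $\min(u,w)$ in $B$ gives a supersolution, because a test function that touches it from below also touches $u$ or $w$.

\begin{lemma}\label{l:minimal}
Let $u$ be minimal in $D$.
\begin{enumerate}
\item The function $u$ is a solution.
\item If $x\in\overline{\Omega(u)}$ and $B_r(x)\Subset D$, then $\sup_{B_r(x)}u\ge cr$. If $d=\dist(x,Z(u))$ and $B_d(x)\subset D$, then $u(x)\ge c_0d$, where $c_0=c_0(n,\lambda,\Lambda)>0$.
\item If $\Omega(u)$ is the disjoint union of open sets $\Omega_1,\Omega_2$, then $u_i=u\chi_{\Omega_i}$ is minimal for $i=1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In a ball $B\Subset\Omega(u)$, solve $F(D^2w)=0$ with $w=u$ on $\partial B$. Comparison and \eqref{e:compare} give $w=u$. Suppose next that $\varphi$ violates the subsolution condition at $x_0$. Put $\tilde\varphi=(1+\eta)\varphi+|x-x_0|^2$ and $\psi=\tilde\varphi-K\tilde\varphi^2$, with $\eta$ small and $K$ large. In a small closed ball $\overline B$ about $x_0$ we have $\M^+(D^2\psi)<0$, $|\nabla\psi|<1$, and $\psi>\varphi$ on $\{\varphi\ge0\}\setminus\{x_0\}$. For small $\tau>0$, \eqref{e:compare} then gives $u\le(\psi-\tau)^+$ in $B$. So $u$ vanishes near $x_0$, which is false.

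(2) The function $cr\big(2^\sigma-(r/|y-x|)^\sigma\big)^+$ is a supersolution when $c$ is small, and it vanishes near $x$. By \eqref{e:compare} it cannot lie above $u$ on $\partial B_r(x)$. This gives the first claim. The second follows by taking $r=d/2$ and using the Harnack inequality.

(3) Each $u_i$ is a continuous supersolution. Let $w\le u_1$ be a supersolution that agrees with $u_1$ outside a compact set. Suppose $\varphi$ touches $w+u_2$ from below at a zero $x_0$, with $\nabla\varphi(x_0)\ne0$. Near $x_0$ the set $\{\varphi>0\}$ is connected, so it lies in just one $\Omega_i$. Thus $\varphi$ touches $w$ or $u_2$, and $|\nabla\varphi(x_0)|\le1$. Hence $w+u_2$ is a supersolution, and it equals $u$.
\end{proof}

By (2), if minimal solutions $u_k$ converge locally uniformly to $u$, then every zero of $u$ is a limit of zeros of $u_k$. Moreover, $u_k$ vanishes for large $k$ on any compact subset of the interior of $Z(u)$.

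\section{Minimal Solutions in the Plane}\label{s:plane}
In this section $n=2$. For $0<\theta<1$, a \emph{$\theta$-chord} of $u$ is a segment with distinct endpoints $P,Q\in Z(u)$ such that
\[
\dist(y,Z(u))\ge\theta\min\{|y-P|,|y-Q|\}\qquad\text{for all }y\in[P,Q].
\]
The main step is to show that a minimal solution has no short $\theta$-chords.

\begin{lemma}\label{l:chord}
There is $R=R(\theta,\lambda,\Lambda)$ such that a minimal solution in $B_R$ has no $\theta$-chord of length one with an endpoint at the origin.
\end{lemma}

\begin{proof}
Suppose that $u_k$ is minimal in $B_{4R_k}$, with $R_k\to\infty$, and has such a chord. Let $I_k$ be the chord without its endpoints. By Lemma \ref{l:lip}(1), $u_k$ is $C$-Lipschitz in $B_{R_k}$.

\emph{The competitor.} Let $G_k=(\Omega(u_k)\cap B_{R_k})\setminus I_k$. Let $v_k$ be the Perron solution of $F(D^2v_k)=0$ in $G_k$, with data $0$ on $I_k$ and $u_k$ on the rest of $\partial G_k$. Comparison gives $0\le v_k\le u_k$, so the data are attained on $Z(u_k)$. They are also attained on $\partial B_{R_k}$ and on each side of $I_k$, by exterior ball barriers. Extend $v_k$ by $0$ on $I_k$ and by $u_k$ outside $G_k\cup I_k$. The result is continuous.

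Let $y\in I_k$ be at distance $d$ from the nearer endpoint. The two halves of $B_{\theta d}(y)\setminus I_k$ lie in $G_k$, and $v_k\le u_k\le Cd$ there. By \eqref{e:bdry}, both one-sided normal derivatives of $v_k$ at $y$ exist and are at most $C/\theta$. Let $m_k$ be their supremum over $y\in I_k$ and over both sides.

At points outside $G_k\cup I_k$, a function that touches $v_k$ from below also touches $u_k$. If $v_k$ has a zero in $G_k$, then it vanishes nearby. At a point of $I_k$, a function that touches $v_k$ from below has gradient at most $m_k$. Hence $v_k$ is a $\max(1,m_k)$-supersolution. Since $u_k$ is minimal and $v_k=0<u_k$ on $I_k$, we conclude that
\[
1<m_k\le C/\theta,\qquad v_k\in\mathcal P(m_k)\ \text{in }B_{R_k}.
\]

\emph{The limit.} Choose $y_k\in I_k$ at which one of the two normal derivatives is at least $m_k-1/k$. Apply a rigid motion and a dilation to $u_k$ and $v_k$, so that the endpoint nearer to $y_k$ becomes $0$, $y_k$ becomes $e_1$, and the chosen side becomes the upper one. The new domains still exhaust $\R^2$. By Lemmas \ref{l:closed} and \ref{l:lip}, along a subsequence
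\[
m_k\to m\ge1,\qquad u_k\to u\in\mathcal P(1),\qquad v_k\to v\in\mathcal P(m).
\]
Here $0\le v\le u$ and $u(0)=0$. By Lemma \ref{l:lip}(3), $u$ is $1$-Lipschitz and $v$ is $m$-Lipschitz. The function $u$ solves the limiting equation in $B=B_\theta(e_1)$. The function $v$ solves it in the upper half $B^+$ and vanishes on the horizontal diameter. By \eqref{e:bdry}, $\partial_2v(e_1)=m$ from above.

Thus $mx_2-v$ is nonnegative in $B^+$, and it vanishes at $e_1$ together with its normal derivative. The Hopf lemma gives $v=mx_2$ in $B^+$. By Lemma \ref{l:lip}(2) this identity holds in the whole upper half-plane. Consequently
\[
mx_2\le u(x)\le|x|\qquad\text{for }x_2>0.
\]
At $x=e_2$ this forces $m=1$ and $u(e_2)=1$. By the strong maximum principle, $u=x_2$ in the upper half-plane. So $u$ is a nonnegative solution of the equation in $B$ which vanishes at the center but is positive in $B^+$. This contradicts the strong maximum principle.
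\end{proof}

We next classify the limits of minimal solutions. We use the theorem of Bunt and Motzkin: a nonempty closed set $K\subset\R^n$ is convex if every point has a unique nearest point in $K$ \cite[Theorem 1.2.4]{Sch}.

\begin{proposition}\label{p:limit}
Let $u_k$ be minimal in $B_{R_k}$, with $R_k\to\infty$ and $0\in\partial\Omega(u_k)$. A subsequence converges locally uniformly to a function $u$ with $0\in\partial\Omega(u)$. Every component of $\Omega(u)$ is a half-plane on which $u$ is affine, with slope in $[c_0,1]$.
\end{proposition}

\begin{proof}
Section \ref{s:prelim} gives a $1$-Lipschitz limit $u\in\mathcal P(1)$ with $0\in\partial\Omega(u)$ and $u\ge c_0\dist(\cdot,Z(u))$.

Suppose that $x\in\Omega(u)$ has two nearest points $P\ne Q$ in $Z(u)$. The midpoint $x'=(x+P)/2$ has $P$ as its only nearest point in $Z(u)$. Hence any zeros $P_k$ of $u_k$ nearest to $x'$ converge to $P$. Define $Q_k\to Q$ in the same way. Since $(Q-P)\cdot(x'-P)>0$, there are $\theta,r>0$ such that, for large $k$,
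\[
\dist(y,Z(u_k))\ge|x'-P_k|-|x'-y|\ge\theta|y-P_k|\qquad\text{for }y\in[P_k,Q_k]\cap B_r(P_k).
\]
The same holds near $Q_k$. The rest of the segment stays in a compact subset of $B_{|x-P|}(x)\subset\Omega(u)$. After reducing $\theta$, we see that $[P_k,Q_k]$ is a $\theta$-chord of $u_k$ for all large $k$. This contradicts Lemma \ref{l:chord}.

Now let $G$ be a component of $\Omega(u)$ and put $K=\R^2\setminus G$. A point of $G$ has the same nearest points in $K$ as in $Z(u)$, so $K$ is convex. Choose new coordinates with $0\in K\subset\{x_2\le0\}$, and set
\[
w=u\chi_G,\qquad\beta=\inf_{x_2>0}\frac{w(x)}{x_2},\qquad h=w-\beta x_2 .
\]
The Harnack inequality and the Hopf barrier give $h(x)\ge c\,x_2\,h(Re_2)/R$ in $B_R^+$ for every $R$. By the definition of $\beta$, it follows that $h(Re_2)=o(R)$ as $R\to\infty$. The strong maximum principle then shows that every limit of $h(Rx)/R$ vanishes in the closed upper half-plane. In particular,
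\[
c_0\dist(\pm Re_1,K)\le w(\pm Re_1)=o(R).
\]
Since $K$ is closed, convex and contains $0$, it contains the line $\{x_2=0\}$. As $G$ is connected, it is the upper half-plane. Finally, \eqref{e:bdry} gives $[\nabla w]_{C^\alpha(B_R^+)}\le CR^{-\alpha}$ for all $R$, so $w$ is affine in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:plane}]
Let $0$ be a free boundary point. We claim that
\begin{equation}\label{e:nocrit}
|\nabla u|\ge c_0/2\qquad\text{in $\Omega(u)$ near }0.
\end{equation}
Otherwise the bound fails at points $x_k\to0$. Translate a zero nearest to $x_k$ to the origin, and dilate by $\dist(x_k,Z(u))$. Proposition \ref{p:limit} and interior $C^1$ convergence then give a contradiction.

Proposition \ref{p:limit} also applies to the dilations of $u$ about $0$. Disjoint half-planes have parallel boundaries, so after a rotation a limit has the form $\beta_1x_2^++\beta_2(-x_2-b)^+$ with $b\ge0$. If $b>0$, we dilate further to remove the second half-plane from $B_4$. Thus, for any $\eta>0$, we may assume that \eqref{e:nocrit} holds in $\Omega(u)\cap B_4$, that $u$ is $C$-Lipschitz in $B_4$, and that
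\[
|u-\beta_1x_2^+-\beta_2(-x_2)^+|\le\eta\qquad\text{in }B_4,
\]
where $\beta_1\in[c_0,1]$ and $\beta_2\in\{0\}\cup[c_0,1]$. If $\beta_2=0$, Lemma \ref{l:minimal}(2) shows that $u=0$ in $B_2\cap\{x_2\le-C\eta\}$, and Theorem \ref{t:flat} applies for small $\eta$.

Suppose $\beta_2>0$. By \eqref{e:nocrit} there is a smooth vector field $X$ on $\Omega(u)\cap B_4$ with $|X|\le1$ and $X\cdot\nabla u\ge c_0/4$. For $x\in\Omega(u)\cap B_2$, let $T(x)$ be the first point on the forward flow line of $x$ at which $u\ge2\eta$. The map $T$ is continuous and $|T(x)-x|\le8\eta/c_0$. Its second coordinate never vanishes, because $u\le\eta$ on $\{x_2=0\}$. The sign of this coordinate splits $\Omega(u)\cap B_2$ into two open sets $\Omega_\pm$, and
\[
B_2\cap\{\pm x_2>9\eta/c_0\}\subset\Omega_\pm\subset\{\pm x_2>-9\eta/c_0\}.
\]
By Lemma \ref{l:minimal}(3) and (1), both functions $u\chi_{\Omega_\pm}$ are solutions in $B_2$. For small $\eta$, Theorem \ref{t:flat} shows that their free boundaries are $C^{1,\alpha}$ graphs. If both pass through $0$, they are tangent there, because $\Omega_+$ and $\Omega_-$ are disjoint.
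\end{proof}

\begin{proof}[Proof of Corollary \ref{c:liouville}]
If $u$ had no zeros, it would be constant by the Harnack inequality, contrary to Lemma \ref{l:minimal}(2). So Proposition \ref{p:limit} applies to the constant sequence $u_k=u$, after a translation. By Lemma \ref{l:minimal}(3) and (1), the slope on each half-plane is one.
\end{proof}

\begin{remark}\label{r:double}
The function $|x_2|$ is minimal. Indeed, let $w\le|x_2|$ be a supersolution that equals $|x_2|$ outside $B_R$, and suppose that $w<x_2$ somewhere. Put $\psi=(1+\eta)x_2+\eta x_2^2$. For small $\eta>0$, the maximum of $\psi-w$ over $\overline{B_R^+}$ is attained in the interior. This is impossible, since $\M^-(D^2\psi)>0$ and $|\nabla\psi|>1$ there. The lower half-plane is treated in the same way.
\end{remark}

\section{The Axially Symmetric Cone}\label{s:cone}
In $\R^3$ write $\rho=\sqrt{x_1^2+x_2^2}$ and $z=x_3$. The eigenvalues of the Hessian of a function $\psi(\rho,z)$ are $\psi_\rho/\rho$ and the two eigenvalues of its Hessian in the $(\rho,z)$-plane.

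For $a>0$, let $g$ be the even solution of
\[
(1+t^2)g''+a(g-tg')=0,\qquad g(0)=p_0>0,
\]
and put $p=g-tg'$. Then $p'=-tg''=atp/(1+t^2)$, so
\begin{equation}\label{e:p}
p(t)=p_0(1+t^2)^{a/2},\qquad g'(t)=-a\int_0^t\frac{p(\tau)}{1+\tau^2}\,d\tau .
\end{equation}
Thus $g$ is strictly concave and has exactly one positive zero $t_0$, and $p^2+g'^2$ increases for $t>0$. We fix $p_0$ by requiring that $p^2+g'^2=1$ at $t_0$. Define
\[
U(\rho,z)=\rho\,g(z/\rho),\qquad u_a=U^+,
\]
with $u_a=0$ on the axis. For $a=n-2$, $U$ is the profile of the axially symmetric cone for the Laplacian in $\R^n$ studied in \cite{AC,CJK,DJ}.

With $t=z/\rho=\tan\theta$ we have
\begin{equation}\label{e:hess}
U_\rho=p,\qquad U_z=g',\qquad D^2_{\rho,z}U=-\frac{ap}{\rho}\,e\otimes e,\qquad e=(-\sin\theta,\cos\theta).
\end{equation}
The eigenvalues of $D^2U$ in $\R^3$ are therefore $-ap/\rho$, $0$ and $p/\rho$, and $F_a(D^2U)=0$. The function $u_a$ is $1$-Lipschitz, and $|\nabla U|=1$ on the cone $|z|=t_0\rho$ away from the vertex. At the vertex the subsolution condition is vacuous, because $\Omega(u_a)$ is an open cone that lies in no half-space. Hence $u_a$ is a solution.

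By a \emph{barrier} we mean a continuous function $V\ge0$ on $\R^3$ which equals $\psi^+$ near $\overline{\Omega(V)}$, where $\psi$ is smooth, and whose dilates $V_\tau(x)=\tau V(x/\tau)$ converge pointwise to $u_a$ as $\tau\to0$. We distinguish two kinds.
\begin{itemize}
\item A \emph{lower barrier} vanishes near $0$ and satisfies $V<u_a$ on $\overline{\Omega(V)}$, $F_a(D^2\psi)>0$ in $\Omega(V)$, and $|\nabla\psi|>1$ on $\partial\Omega(V)$.
\item An \emph{upper barrier} satisfies $V>u_a$ on $\overline{\Omega(u_a)}$, $F_a(D^2\psi)<0$ in $\Omega(V)$, and $0<|\nabla\psi|<1$ on $\partial\Omega(V)$.
\end{itemize}

\begin{lemma}\label{l:slide}
If a lower barrier exists, then statement (1) of Theorem \ref{t:space} holds for that value of $a$. If an upper barrier exists as well, then so does statement (2).
\end{lemma}

\begin{proof}
Let $V$ be a lower barrier, $B$ a ball, and $w\in C(\overline B)$ a supersolution with $w\ge u_a$ on $\partial B$. Consider the condition
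\[
w>V_\tau\qquad\text{on }\overline B\cap\overline{\Omega(V_\tau)}.
\]
It is open in $\tau$, holds vacuously for large $\tau$, and never fails at a point of $\partial B$. If it fails for some $\tau$, take the largest such value. Then $w\ge V_\tau$ in $B$, and the dilate of $\psi$ touches $w$ from below at a point of $B\cap\overline{\Omega(V_\tau)}$. This contradicts one of the two conditions defining a supersolution. Letting $\tau\to0$ gives $w\ge u_a$.

Next let $V$ be an upper barrier, and let $w$ be a solution that agrees with $u_a$ outside a compact subset of $B$. Consider the condition $V_\tau>w$ on $\overline B\cap\overline{\Omega(w)}$. It holds for large $\tau$, since $V(0)>0$, and it never fails on $\partial B$. At the largest $\tau$ for which it fails, $V_\tau$ would touch $w$ from above at a point of $B\cap\overline{\Omega(w)}$. This is impossible for a subsolution. Hence $w\le u_a$, and $w=u_a$ by the first part.
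\end{proof}

\section{Barriers for Large $a$}\label{s:convex}
Assume $a\ge100$. By \eqref{e:p}, $-g'\ge ap_0t$ for $t\ge0$, so $g\le p_0(1-at^2/2)$. Therefore
\begin{equation}\label{e:large}
at_0^2\le2,\qquad\text{and}\qquad p_0\le p\le3p_0,\quad atp\le-3g'\quad\text{on }[0,t_0].
\end{equation}
Let $\mathcal L=\partial_{\rho\rho}+\partial_{zz}+(a/\rho)\partial_\rho$. For axially symmetric $\psi$ we have $F_a(D^2\psi)\ge\mathcal L\psi$, with equality when $\psi_\rho/\rho$ is the largest eigenvalue.

Both barriers start from $\psi_0=U(R(\rho),z)$, where
\begin{equation}\label{e:R}
\rho^2=R^2(1-y),\qquad y=\pm R^{-4}.
\end{equation}
For the plus sign we take $R\ge1$, and $R$ is a smooth function of $\rho^2\ge0$. For the minus sign we take $R\ge2$, which corresponds to $\rho\ge\rho_1:=\sqrt{17}/2$. In both cases $-1/16\le y\le1$, and differentiation gives
\begin{equation}\label{e:Rder}
k:=\frac{RR'}{\rho}=\frac1{1+y},\qquad 1-R'^2=\frac{y(3+y)}{(1+y)^2},\qquad RR''=\frac{2y(3-y)}{(1+y)^3}.
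\end{equation}
In this section $g$, $p$ and $\theta$ are evaluated at $t=z/R$. By \eqref{e:hess},
\begin{equation}\label{e:L}
\begin{aligned}
\mathcal L\psi_0&=\frac pR\Big[a\sin^2\theta\,(1-R'^2)+RR''+a(k-1)\Big]\\
&=\frac pR\,\frac y{1+y}\Big[a\sin^2\theta\,\frac{3+y}{1+y}+\frac{2(3-y)}{(1+y)^2}-a\Big].
\end{aligned}
\end{equation}
Where $\psi_0\ge0$ we have $a\sin^2\theta\le2$, so the last bracket is at most $14-a$. Thus $\mathcal L\psi_0$ and $y$ have opposite signs there.

\begin{lemma}\label{l:upper}
For $a\ge100$ there is an upper barrier.
\end{lemma}

\begin{proof}
Take the plus sign in \eqref{e:R} and let $V=\psi_0^+$. Since $R>\rho$ and $U_\rho>0$, we have $V>u_a$ on $\overline{\Omega(u_a)}$; at the vertex, $V(0)=p_0$. Since $R-\rho$ is bounded, $V_\tau\to u_a$. On the free boundary $|t|=t_0$, so $|\nabla\psi_0|^2=p^2R'^2+g'^2\in(0,1)$.

By \eqref{e:hess}, the planar Hessian of $\psi_0$ is the sum of a negative semidefinite matrix and $\operatorname{diag}(pR'',0)$. Also $\partial_\rho\psi_0/\rho=pk/R$. Hence
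\[
\mu_{\max}(D^2\psi_0)\le\frac pR\max(k,RR'').
\]
If $y\le1/3$, then $k-RR''=(1-y)(1-3y)/(1+y)^3\ge0$. So $F_a(D^2\psi_0)=\mathcal L\psi_0<0$ at such points of $\Omega(V)$. If $y\ge1/3$, then $k\le3/4$. Moreover $RR''\le4/5$, because $2y^3+11y^2-9y+2>0$ for $y\ge0$. Replacing $k$ by $4/5$ in the first line of \eqref{e:L}, we get
\[
F_a(D^2\psi_0)\le\frac pR\Big[2+\frac45-\frac a5\Big]<0 .
\]
This bound extends to the axis by continuity.
\end{proof}

\begin{lemma}\label{l:lowerlarge}
For $a\ge100$ there is a lower barrier.
\end{lemma}

\begin{proof}
Take the minus sign in \eqref{e:R}, and put
\[
\psi=\psi_0-4p_0(\rho_1/\rho)^{a-1}\qquad\text{for }\rho\ge\rho_1.
\]
At $\rho=\rho_1$ we have $\psi\le-2p_0$, so $V=\psi^+$ extends continuously by zero to $\rho<\rho_1$. Since $R<\rho$, we have $\psi<U$. Also $V_\tau\to u_a$. As $\mathcal L\rho^{1-a}=0$, we obtain $F_a(D^2\psi)\ge\mathcal L\psi_0>0$ in $\Omega(V)$.

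It remains to check the gradient on $\{\psi=0\}$. From \eqref{e:p} and $p=g-tg'$ we compute
\[
\frac d{dt}\big(1-p^2-g'^2-2apg\big)=-\frac{2a(a+1)\,tpg}{1+t^2}.
\]
The expression in parentheses vanishes at $t_0$. Integrating from $|t|$ to $t_0$ and using the last inequality in \eqref{e:large}, we find
\begin{equation}\label{e:deficit}
1-p^2-g'^2\le2apg+3(a+1)g^2\qquad\text{for }|t|\le t_0.
\end{equation}
On $\{\psi=0\}$ we have $Rg=4p_0(\rho_1/\rho)^{a-1}$. Hence $\psi_\rho=pR'+(a-1)gR/\rho$ and $\psi_z=g'$. By \eqref{e:R} and \eqref{e:Rder}, $k\ge1$, $R'^2-1\ge2R^{-4}$ and $R^2/\rho^2\ge16/17$. With \eqref{e:deficit} this gives
\[
\begin{aligned}
|\nabla\psi|^2-1&\ge2p^2R^{-4}-2pg+\Big(\frac{16}{17}(a-1)^2-3(a+1)\Big)g^2\\
&\ge2p^2R^{-4}-2pg+\frac{a^2}2g^2 .
\end{aligned}
\]
The right side is positive if $g/p<R^{-4}$ or if $g/p\ge4/a^2$. When $R^4\le a^2/4$, one of these two conditions holds. When $R^4>a^2/4$, we have $\rho>R>\rho_1^2$, and so $g/p\le2R^{-(a-1)/2}<R^{-4}$.
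\end{proof}

\section{A Barrier for Small $a$}\label{s:concave}
For small $a$ the zero set of $u_a$ is a thin double cone. The barrier opens a neck at its vertex.

\begin{lemma}\label{l:lowersmall}
There is $a_0>0$ such that a lower barrier exists for $0<a\le a_0$.
\end{lemma}

\begin{proof}
Let $\kappa=1/100$, $h=\sqrt{1+z^2}$ and $s=\sqrt{\rho^2+h^2}$. For $\rho>0$ put
\[
\psi=\psi_0+\kappa a\,w,\qquad\psi_0=U(\rho,h),\qquad w=\rho/s^2 .
\]
Now $g$ and $p$ are evaluated at $t=h/\rho=\tan\theta$, so that $\cos\theta=\rho/s$ and $\sin\theta=h/s$. We show that $V=\psi^+$, extended by zero to the axis, is a lower barrier.

\emph{Position of the barrier.} By \eqref{e:p},
\begin{equation}\label{e:small}
ap_0\theta\le-g'\le ap\,\theta .
\end{equation}
In particular $g(t)\le p_0\big(1-\frac\pi4a(t-1)\big)$ for $t\ge1$, and $t_0\le3/a$. As $a\to0$, we have $p/p_0\to1$ uniformly on $[0,3/a]$. The normalization at $t_0$ and \eqref{e:small} then give $p_0\to1$. Where $\psi\ge0$ we have $g\ge-a$. So for small $a$,
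\begin{equation}\label{e:range}
t\le3/a\quad\text{and}\quad\tfrac12\le p_0\le p\le2\qquad\text{on }\{\psi\ge0\}.
\end{equation}
Thus $V=0$ for $\rho<a/3$. The formula for $\psi$ shows that $V_\tau\to u_a$. Since $\arctan(\zeta/\rho)\ge\zeta/s$ for $0\le\zeta\le h$, \eqref{e:small} gives
\[
U(\rho,z)-U(\rho,h)\ge ap_0\int_{|z|}^h\frac\zeta s\,d\zeta=\frac{ap_0}{2s}>\kappa a\,w .
\]
Hence $\psi<U$.

\emph{The free boundary inequality.} On $\{\psi=0\}$ we have $g<0$, so $t>t_0$ and $p^2+g'^2\ge1$. Moreover
\[
\cos\theta\le1/t_0=-g'(t_0)/p(t_0)\le2a.
\]
We have $w_\rho=(1-2\cos^2\theta)/s^2$, $h'^2=1-h^{-2}$ and $g'h'w_z\ge0$. For small $a$ it follows that
\[
|\nabla\psi|^2\ge p^2+g'^2-\frac{g'^2}{h^2}+2\kappa a\,p\,w_\rho\ge1+\frac{\kappa a/2-Ca^2}{s^2}>1 .
\]

\emph{The interior inequality.} Note that $\psi_\rho\ge p-\kappa a>0$. If $\psi_\rho/\rho$ is the smallest eigenvalue of $D^2\psi$, then $F_a(D^2\psi)>0$. Otherwise
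\[
F_a(D^2\psi)=\psi_{\xi\xi}+a\psi_{\nu\nu}+a\psi_\rho/\rho,
\]
where $\xi=(\xi_1,\xi_2)$ is a unit vector in the $(\rho,z)$-plane and $\nu=(-\xi_2,\xi_1)$. We show that this expression is positive in $\Omega(V)$ for every such $\xi$. Put
\[
\omega=\frac{\rho\xi_1+z\xi_2}{s},\qquad A=\omega^2+\frac{\xi_2^2}{s^2}.
\]
Since $\xi_1\cos\theta=\omega-z\xi_2/s$, the Cauchy--Schwarz inequality gives the first of the bounds
\begin{equation}\label{e:A}
\frac{\xi_1^2\cos^2\theta}{h^2}\le A,\qquad\frac{\cos^2\theta}{s^2}\le2A,
\end{equation}
and the second follows from it. In particular $A>0$.

Let $q=-g'/(apt)$. By \eqref{e:small}, $0<q\le\theta\cot\theta$. Hence $q\le2\cos\theta$ and $1-q\ge\theta^2/3\ge\frac13\sin^2\theta$. Using \eqref{e:hess}, $h''=h^{-3}$ and $h'^2+h^{-2}=1$, we obtain
\[
\begin{aligned}
\frac{\rho}{ap}\Big[(\psi_0)_{\xi\xi}+\frac a\rho(\psi_0)_\rho\Big]&=\omega^2+\frac{1-q}{h^2}\,\xi_2^2\ge\frac A3,\\
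-\frac\rho{ap}(\psi_0)_{\nu\nu}&=\Big(h'\omega+\frac{\xi_2}{sh}\Big)^2+\frac{q\,\xi_1^2}{h^2}\le A+\frac{2\xi_1^2\cos\theta}{h^2}.
\end{aligned}
\]
For the correction term,
\[
\rho\,w_{\xi\xi}=\frac{-4\xi_1\omega\cos\theta-2\cos^2\theta+8\omega^2\cos^2\theta}{s^2}\ge-2\omega^2-\frac{4\cos^2\theta}{s^2}\ge-10A .
\]
The same formula, applied to $\nu$, gives $\rho\,w_{\nu\nu}\ge-6\cos\theta/s^2$. Adding these estimates and using \eqref{e:range}, we find for small $a$ that
\begin{equation}\label{e:final}
\frac\rho a\Big[\psi_{\xi\xi}+a\psi_{\nu\nu}+\frac a\rho\psi_\rho\Big]\ge\frac A{20}+a\Big[\frac{\kappa(1-8\cos\theta)}{s^2}-\frac{4\xi_1^2\cos\theta}{h^2}\Big].
\end{equation}
If $\cos\theta\le10^{-3}$, then $h^2\ge(1-10^{-6})s^2$, and the last bracket is positive. If $\cos\theta\ge10^{-3}$, then by \eqref{e:A} it is at least $-CA$. In both cases the right side of \eqref{e:final} is positive when $a$ is small.
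\end{proof}

\begin{proof}[Proof of Theorem \ref{t:space}]
In $\R^3$, combine Lemma \ref{l:slide} with Lemmas \ref{l:upper}, \ref{l:lowerlarge} and \ref{l:lowersmall}.

For $n>3$, extend $u_a$ and the barriers to be constant in the new variables. This adds zero eigenvalues to their Hessians. Each of the original Hessians has the positive eigenvalue $\psi_\rho/\rho$, so the value of $F_a$ is unchanged when $a\ge1$. When $a<1$ it changes only if the original Hessian is positive definite. In that case the new value is $a$ times the trace, which is still positive. So $u_a$ remains a solution, the barriers keep their properties, and the proof of Lemma \ref{l:slide} applies as written.
\end{proof}

\appendix

\section{The least supersolution}
We include the standard existence argument, in the form that matches our definitions.

\begin{proposition}
Let $\phi\in C(\partial B_1)$ be nonnegative. The class $\mathcal A$ of supersolutions $w\in C(\overline{B_1})$ with $w=\phi$ on $\partial B_1$ has a least element. This element is a minimal solution.
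\end{proposition}

\begin{proof}
The class $\mathcal A$ contains the solution $\bar w$ of $F(D^2\bar w)=0$ with data $\phi$, and it is closed under taking minima.

We first bound its members from below near $\partial B_1$. Let $x_0\in\partial B_1$ and $0<\gamma<\phi(x_0)$. For small $r$, the function
\[
\psi(x)=\gamma\,\frac{(r/|x-y|)^\sigma-2^{-\sigma}}{1-2^{-\sigma}}
\]
satisfies $\M^-(D^2\psi)>0$, and $|\nabla\psi|>1$ on $\{\psi=0\}$. Slide $y$ from $(1+3r)x_0$ to $(1+r)x_0$. Throughout, $\psi\le\gamma<\phi$ on $\partial B_1\cap\{\psi\ge0\}$. As in Lemma \ref{l:slide}, every $w\in\mathcal A$ lies above the final $\psi$, and for this function $\psi(x_0)=\gamma$.

Given $w\in\mathcal A$, solve the equation in $\Omega(w)\cap B_1$ with the boundary values of $w$. As in Lemma \ref{l:chord}, this gives a member of $\mathcal A\cap\mathcal P(1)$ below $w$. These functions are bounded by $\max\phi$. By Lemma \ref{l:lip}(1) and the interior estimate, they are locally uniformly Lipschitz.

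We can therefore choose a decreasing sequence in $\mathcal A\cap\mathcal P(1)$, below $\bar w$, which converges to $\inf\mathcal A$ on a countable dense set. Its limit $u$ is a supersolution by Lemma \ref{l:closed}. The barriers above show that $u$ attains the boundary values $\phi$, so $u\in\mathcal A$. By continuity, $u\le w$ for all $w\in\mathcal A$. Every competitor in the definition of minimality belongs to $\mathcal A$, so $u$ is minimal.
\end{proof}

\end{document}
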